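\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,esint}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\res}{\,\llcorner\,}

\title{Cantor parts and the optimal dimension of the singular set\\ for minimizers of convex energies of linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
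We study local minimizers in $BV$ of $\int F(Du)$ on open subsets of $\R^N$, where $F$ has linear growth and is $\mu$-elliptic. They are of class $C^{1,\alpha}$ outside a closed Lebesgue negligible set, and for $\mu>3$ they can jump. We prove that for $\mu>2$ the singular set of every minimizer, scalar or vector-valued, has zero Hausdorff measure of dimension $N-\frac{2}{\mu-1}$. For every $\mu>3$ this dimension is attained by a continuous minimizer whose derivative has a nonzero Cantor part. Minimizers therefore need not belong to $SBV$, which answers a question of Gmeineder. The examples rest on a barrier whose level sets have positive anisotropic mean curvature. With a weight of class $C^\beta$, $0<\beta\le2$, the dimension bound becomes $N-\frac{\beta}{\mu-1}$, and it is optimal whenever it exceeds $N-1$.
\end{abstract}

\textbf{AMS:} 49N60, 35J70, 26B30, 28A78.

\section{Introduction}

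Convex energies of linear growth appear in the theory of minimal surfaces, in plasticity, and in imaging, where they serve as smooth substitutes for the total variation. Their minimizers are functions of bounded variation, so the derivative may contain a jump part and a Cantor part besides the usual gradient. This paper is about the size of the set on which a minimizer fails to be smooth, and about the kind of singular derivative that this set can carry.

We consider local minimizers $u:\Omega\subset\R^N\to\R^m$ of
\[
\int_\Omega F(Du),
\]
where $F$ grows linearly and is \emph{$\mu$-elliptic} for some $\mu>1$:
\[
\Lambda^{-1}(1+|p|^2)^{-\mu/2}|\xi|^2\le D^2F(p)(\xi,\xi)\le\Lambda(1+|p|^2)^{-1/2}|\xi|^2 .
\]
The area integrand corresponds to $\mu=3$. Anzellotti and Giaquinta \cite{AG} proved that $u$ is of class $C^{1,\alpha}$ outside a relatively closed set $\Sigma_u$ of zero Lebesgue measure. For $\mu\le3$, and under boundedness assumptions, Bildhauer \cite{Bi02} and Beck and Schmidt \cite{BS} showed that $Du$ has no singular part. For $\mu>3$ the only counterexamples were for a long time non-autonomous \cite{GMS,Bi03}; see the discussion in \cite{BBG}. Recently Gmeineder \cite{Gm26} constructed autonomous ones, which jump across a hyperplane.

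Two problems remain. The first is to estimate the Hausdorff dimension of $\Sigma_u$. Estimates are available under strong restrictions on $\mu$ (see \cite{FPS}, and \cite{Gm20} for symmetric gradients), but for $\mu>3$ we know of no bound below $N$. The second is raised in \cite{Gm26}: are jumps the only obstruction to Sobolev regularity? In other words, do minimizers belong to $SBV_{loc}$ when $\mu>3$? We show that
\begin{equation}\label{eq:intro}
\Hs^{N-\frac{2}{\mu-1}}(\Sigma_u)=0\qquad\text{for every }\mu>2,
\end{equation}
that the exponent is optimal for every $\mu>3$, and that $SBV$ regularity fails for every $\mu>3$.

Our examples bear some resemblance to the way in which Jalalzai \cite{J}, following Caselles, Chambolle and Novaga \cite{CCN}, locates the discontinuities of minimizers of the anisotropic total variation. A jump is a place where different level sets meet. One writes them as graphs and compares their anisotropic mean curvatures. In \cite{J} a fidelity term makes these curvatures different, and so keeps the level sets apart. Here there is no fidelity term, and the level sets are kept apart only by the strict convexity of $F$ at large gradients. Curvature now acts in the opposite direction. For $\mu>3$, the curvature of a slightly bent family of graphs outweighs this strict convexity. The family then acts as a barrier which presses the level sets of $u$ against a hyperplane, and this can be done along a Cantor set of hyperplanes at once.

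Section 2 collects the notation and the hypotheses. In Section 3 we show that a bounded function of $\nabla u$ is weakly differentiable, and that $u$ is regular wherever $\nabla u$ has a finite limit in measure. Section 4 contains the main results. We prove \eqref{eq:intro}, with no boundedness or symmetry assumption, and we construct the examples. For a class of integrands that includes the standard model, we also find exactly which compact families of parallel hyperplanes can lie in a singular set. It is observed in \cite{J} that a rough weight creates discontinuities. In Section 5 we quantify this effect: a weight of class $C^\beta$ changes the codimension into $\frac{\beta}{\mu-1}$. Section 6 describes what is left open.

We assume $N\ge2$ throughout. In one variable the minimizers of an autonomous energy of this type are affine. Accordingly, the examples of Section 4 depend on several variables, although their boundary values depend on $x_N$ only.

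\section{Mathematical preliminaries}

In what follows $\Omega$ is an open subset of $\R^N$, $x=(x',x_N)$, and $\jp p=\sqrt{1+|p|^2}$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Functions of bounded variation and Sobolev functions}

For $u\in BV_{loc}(\Omega,\R^m)$ we write $Du=\nabla u\,\Leb^N+D^su$. The singular part $D^su$ is the sum of the jump part and of the Cantor part $D^cu$, and $u\in SBV_{loc}$ means that $D^cu=0$. The measure $|Du|$ vanishes on $\Hs^{N-1}$-negligible sets. Each partial derivative $D_iu$ is obtained by integrating the derivatives of the restrictions of $u$ to the lines parallel to $e_i$. If $F$ is convex with linear growth, we set $F^\infty(p)=\lim_{t\to\infty}F(tp)/t$ and
\[
F(Du)=F(\nabla u)\Leb^N+F^\infty(D^su),\qquad F^\infty(D^su)=F^\infty\Big(\frac{dD^su}{d|D^su|}\Big)|D^su| .
\]
For $0\le\zeta\in C_c(\Omega)$ the functional $\int\zeta F(Du)$ is lower semicontinuous under weak-$*$ convergence in $BV$. For a mollifier $\varrho$, Jensen's inequality gives $F(\nabla(\varrho*u))\le\varrho*F(Du)$. We refer to \cite{AFP} for this material.

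We also need two facts from \cite[Sections 2.4.3, 4.8 and 4.9.2]{EG}.

\begin{prop}\label{prop:fine}
$(i)$ If $G\in L^1_{loc}(\Omega)$ and $0<\delta<N$, then $r^\delta\fint_{B_r(x)}|G|\to0$ as $r\to0$ for $\Hs^{N-\delta}$-a.e.\ $x$.

$(ii)$ If $Y\in W^{1,2}_{loc}(\Omega)$, then $\Hs^{N-1}$-a.e.\ point is a Lebesgue point of $Y$. On almost every line of a given direction, the precise representative of $Y$ is locally absolutely continuous with derivative in $L^2_{loc}$.
\end{prop}

\subsection{Energies of linear growth}

The integrand $F\in C^2(\R^{m\times N})$ always satisfies, for some $\mu>1$ and $\Lambda\geq1$,
\begin{itemize}
\item[\textbf{(H1)}] $\Lambda^{-1}|p|-\Lambda\le F(p)\le\Lambda\jp p$,
\item[\textbf{(H2)}] $\Lambda^{-1}\jp p^{-\mu}|\xi|^2\le D^2F(p)(\xi,\xi)\le\Lambda\jp p^{-1}|\xi|^2$.
\end{itemize}
Then $DF$ is bounded and strictly monotone. Note that (H2) persists when $\mu$ is increased. The standard model is
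\begin{equation}\label{eq:model}
F_\mu(p)=f(|p|),\qquad f''(s)=(1+s^2)^{-\mu/2},\qquad f(0)=f'(0)=0 .
\end{equation}
In view of Section 5 we allow a weight $w:\Omega\to(0,\infty)$ such that, for some $\beta\in(0,2]$,
\begin{itemize}
\item[\textbf{(H3)}] $w\in C^{0,\beta}_{loc}(\Omega)$ if $\beta\le1$, and $w\in C^{1,\beta-1}_{loc}(\Omega)$ if $\beta>1$.
\end{itemize}
The autonomous case is $w=1$, $\beta=2$. We put $\E(u,U)=\int_Uw\,F(Du)$.

\begin{deff}
A function $u\in BV_{loc}(\Omega,\R^m)$ is a \emph{local minimizer} if $\E(u,U)\le\E(v,U)$ whenever $U\Subset\Omega$ is open, $v\in BV_{loc}(\Omega,\R^m)$, and $v-u$ has compact support in $U$. A point $x\in\Omega$ is \emph{regular} if there is $p\in\R^{m\times N}$ such that
\[
\lim_{r\to0}r^{-N}|Du-p\Leb^N|(B_r(x))=0 .
\]
The other points form the \emph{singular set} $\Sigma_u$.
\end{deff}

The terminology is justified by the following theorem.

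\begin{thm}[{\cite[Theorem 1.1]{AG}}]\label{thm:AG}
Assume (H1), (H2) and $w=1$. A local minimizer is of class $C^{1,\alpha}$, for some $\alpha>0$, in a neighborhood of each regular point.
\end{thm}

Thus for $w=1$ the set $\Sigma_u$ is relatively closed, and its complement is the largest open set on which $u$ is $C^1$. The non-autonomous version of this theorem is not used in our proofs; see \cite{AG,FPS}.

\section{Consequences of minimality for a general weight}

In this section (H1)--(H3) hold with $\mu>2$, and $u$ is a local minimizer. We set
\[
W(p)=\jp p^{-\mu/2}\,(1,p)\in\R\times\R^{m\times N},\qquad Y=W(\nabla u).
\]
The map $W$ is injective and
\begin{equation}\label{eq:W}
|W(p)|=\jp p^{-\frac{\mu-2}{2}},\qquad|DW(p)|\le C\jp p^{-\mu/2}.
\end{equation}
With $W(\infty)=0$, it is a homeomorphism of the one-point compactification of $\R^{m\times N}$ onto a compact set. So $Y$ is bounded, and its zeros correspond to infinite gradients.

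\subsection{Translations of the gradient}

\begin{lem}\label{lem:defect}
For all $p,q$ one has $F(p)+F(q)-2F(\frac{p+q}2)\ge c\,|W(p)-W(q)|^2$.
\end{lem}

\begin{proof}
We may assume $|p|\le|q|$. The left side equals
\[
\int_0^1\min(t,1-t)\,D^2F(p+t(q-p))(q-p,q-p)\,dt .
\]
If $|q-p|\le\jp p/2$, then $\jp\cdot$ is comparable to $\jp p$ on the segment $[p,q]$. The integral is at least $c\jp p^{-\mu}|q-p|^2$, and we conclude by \eqref{eq:W}. Otherwise we keep only the values $t\le\jp p/(4|q-p|)$, which are less than $1/2$. This gives the lower bound $c\jp p^{2-\mu}=c|W(p)|^2$, which suffices because $|W(q)|\le|W(p)|$.
\end{proof}

Second order estimates in this setting are usually proved for approximating problems \cite{Bi03,BS}. We work on $u$ itself, and compare it with two opposite inner variations and with a convex combination. This device comes from Valkonen \cite{V} and Chambolle and \L asica \cite{CL}, who used it in place of level sets to study jumps in denoising.

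\begin{prop}\label{prop:transl}
For every open $U\Subset\Omega$ there are $C,h_0>0$ such that
\[
\int_U|Y(x+h)-Y(x)|^2\,dx\le C|h|^\beta\qquad\text{for }|h|<h_0 .
\]
In particular $Y\in W^{1,2}_{loc}(\Omega)$ if $\beta=2$.
\end{prop}

\begin{proof}
Take $U\Subset U'\Subset\Omega$ and $\zeta\in C^\infty_c(U')$ equal to $1$ near $\overline U$. For a unit vector $e$ and small $|t|$, the map $T_t(y)=y+t\zeta(y)e$ is a diffeomorphism of $\Omega$ which preserves $U'$. Let $u_t=u\circ T_t^{-1}$ and
\[
g(t)=g(t;y,p)=F\big(p\,DT_t(y)^{-1}\big)\det DT_t(y).
\]
Define $g^\infty$ in the same way from $F^\infty$. The measure $Du_t$ is the image under $T_t$ of $Du\,(DT_t)^{-1}\det DT_t$, so
\[
\E(u_t,U')=\int_{U'}w(T_ty)\,g(t;y,\nabla u)\,dy+\int_{U'}w(T_ty)\,g^\infty\Big(t;y,\frac{dD^su}{d|D^su|}\Big)d|D^su| .
\]
The matrix $q(t)=p\,DT_t^{-1}$ satisfies $|q|\ge c|p|$ and $|q|+|q'|+|q''|\le C|p|$. By (H1), the boundedness of $DF$ and the upper bound in (H2), we get $|g|+|g'|+|g''|\le C\jp p$. With $w_\pm=w(T_{\pm t}y)$ and $w=w(y)$, Taylor's formula and (H3) give
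\begin{align*}
w_+g(t)+w_-g(-t)-2wg(0)&=(w_++w_--2w)g(0)+(w_+-w_-)\,t\,g'(0)+O(t^2\jp p)\\
&\le C|t|^\beta\jp p .
\end{align*}
Replacing $p$ by $sp$, dividing by $s$ and letting $s\to\infty$, we obtain the same inequality for $g^\infty$, with $|p|$ on the right. Writing $\E$ for $\E(\cdot,U')$, it follows that
\[
\E(u_t)+\E(u_{-t})-2\E(u)\le C|t|^\beta .
\]
Both $u_{-t}$ and $(u+u_t)/2$ are competitors for $u$. Hence
\[
\E(u_t)+\E(u)-2\E\Big(\frac{u+u_t}2\Big)\le\E(u_t)-\E(u)\le C|t|^\beta .
\]
The singular parts give a nonnegative contribution to the left side, since $F^\infty$ is convex and positively $1$-homogeneous. By Lemma \ref{lem:defect}, the absolutely continuous parts contribute at least $c\int_U|W(\nabla u_t)-W(\nabla u)|^2$. Finally $\nabla u_t=\nabla u(\cdot-te)$ on $U$ for small $|t|$, and all constants are independent of $e$.
\end{proof}

\subsection{A criterion for regular points}

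The next statement asks nothing about $D^su$ or about the large values of $\nabla u$.

\begin{prop}\label{prop:crit}
Let $x_0\in\Omega$ and $p_0\in\R^{m\times N}$. Assume that for every $\e>0$
\begin{equation}\label{eq:meas}
\big|\{x\in B_r(x_0):|\nabla u(x)-p_0|>\e\}\big|=o(r^N)\qquad\text{as }r\to0 .
\end{equation}
Then $x_0$ is regular. In particular, every Lebesgue point of $Y$ with a nonzero Lebesgue value is regular.
\end{prop}

\begin{proof}
Write $B_r=B_r(x_0)$, $\sigma=w\,DF(\nabla u)$ and $\sigma_0=w(x_0)DF(p_0)$. Let $v$ be the difference between $u$ and the affine map of gradient $p_0$ that has the same mean on $B_r$. Take $\zeta\in C^1_c(B_r)$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{r/2}$ and $|\nabla\zeta|\le4/r$.

The competitor $u+t\zeta v$ has singular derivative $(1+t\zeta)D^su$. Its energy is therefore differentiable at $t=0$, and
\[
\int\sigma:(\zeta\nabla v+v\otimes\nabla\zeta)\,dx+\int\zeta w\,F^\infty(D^su)=0 .
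\]
We subtract the identity $\int\sigma_0:D(\zeta v)=0$ and find
\begin{equation}\label{eq:EL}
\int\zeta(\sigma-\sigma_0):\nabla v\,dx+\int\zeta\big(wF^\infty(D^su)-\sigma_0:D^su\big)=-\int(\sigma-\sigma_0):(v\otimes\nabla\zeta)\,dx .
\end{equation}
Integrating (H2) along segments starting at $p_0$ gives, with $c$ depending on $p_0$,
\[
\big(DF(p_0+z)-DF(p_0)\big):z\ge c\min(|z|^2,|z|),\qquad F^\infty(z)-DF(p_0):z\ge c|z| .
\]
Replacing $w$ by $w(x_0)$ on the left of \eqref{eq:EL} produces an error of at most $C\operatorname{osc}_{B_r}w\cdot|Dv|(B_r)$. By the H\"older and Sobolev--Poincar\'e inequalities, the right side of \eqref{eq:EL} is at most
\[
\frac4r\,\|\sigma-\sigma_0\|_{L^N(B_r)}\|v\|_{L^{\frac N{N-1}}(B_r)}\le C\Big(\fint_{B_r}|\sigma-\sigma_0|^N\Big)^{1/N}|Dv|(B_r).
\]
The mean value tends to $0$ by \eqref{eq:meas}, because $\sigma$ is locally bounded. We have shown that
\[
\int_{B_{r/2}}\min(|\nabla v|^2,|\nabla v|)\,dx+|D^su|(B_{r/2})\le\omega(r)\,|Dv|(B_r),\qquad\omega(r)\to0 .
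\]
Let $E(r)=r^{-N}|Du-p_0\Leb^N|(B_r)$ and $0<\e<1$. Since $|z|\le\e+\e^{-1}\min(|z|^2,|z|)$, we obtain
\[
E(r/2)\le C\e+\frac{2^N\omega(r)}\e E(r)\le C\e+\frac12E(r)
\]
for $r\le r_\e$. As $E$ is bounded on $[r_\e/2,r_\e]$, iteration gives $\limsup_{r\to0}E(r)\le2C\e$. So $E(r)\to0$.

A Lebesgue value of $Y$ lies in the closure of the range of $W$. If it is nonzero, it equals $W(p_0)$ for some $p_0$, and \eqref{eq:meas} follows from the continuity of $W^{-1}$.
\end{proof}

\subsection{The points of infinite gradient}

It remains to count the zeros of $Y$. By \eqref{eq:W} a negative power of $|Y|$ is locally integrable:
\begin{equation}\label{eq:neg}
|Y|^{-\frac2{\mu-2}}=\jp{\nabla u}\in L^1_{loc}(\Omega).
\end{equation}
Zero sets of Sobolev functions with this property were estimated by Jiang and Lin \cite{JL}. We give the argument in a form that also covers fractional differentiability. Below, $Y_{x,r}$ is the mean of $Y$ on $B_r(x)$.

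\begin{lem}\label{lem:dim}
Let $0<\kappa\le2$ and let $U\Subset\Omega$ be open. Assume that there is $0\le G\in L^1(U)$ such that, for all sufficiently small balls in $U$,
\begin{equation}\label{eq:poinc}
\fint_{B_r(x)}|Y-Y_{x,r}|^2\le Cr^\kappa\fint_{B_r(x)}G .
\end{equation}
Then $\Hs^{N-\frac\kappa{\mu-1}}(\Sigma_u\cap U)=0$.
\end{lem}

\begin{proof}
Let $\delta=\kappa/(\mu-1)$, so that $\kappa-\delta=(\mu-2)\delta>0$. By Proposition \ref{prop:fine}$(i)$, it is enough to show that $x\in U$ is regular whenever
\begin{equation}\label{eq:good}
\fint_{B_r(x)}\big(G+\jp{\nabla u}\big)=o(r^{-\delta}).
\end{equation}
At such a point the left side of \eqref{eq:poinc} is $o(r^{(\mu-2)\delta})$. Summing over dyadic radii, we see that $Y_{x,r}$ has a limit $Y^*$ and that
\[
\fint_{B_r(x)}|Y-Y^*|=o\big(r^{(\mu-2)\delta/2}\big).
\]
If $Y^*=0$, then \eqref{eq:neg} and Jensen's inequality give
\[
r^\delta\fint_{B_r(x)}\jp{\nabla u}\ge r^\delta\Big(\fint_{B_r(x)}|Y|\Big)^{-\frac2{\mu-2}}\longrightarrow\infty ,
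\]
which contradicts \eqref{eq:good}. So $Y^*\ne0$, and Proposition \ref{prop:crit} applies.
\end{proof}

\section{The singular set}

Throughout this section $w=1$ and
\[
\delta=\frac2{\mu-1}.
\]

\subsection{The upper bound}

\begin{thm}\label{thm:upper}
Let $F$ satisfy (H1) and (H2) with $\mu>2$, and let $u\in BV_{loc}(\Omega,\R^m)$ be a local minimizer. Then
\[
\Hs^{N-\delta}(\Sigma_u)=0 .
\]
Moreover, for almost every line $\ell$ of a given direction, and every compact segment $J\subset\ell\cap\Omega$ that meets $\Sigma_u$,
\begin{equation}\label{eq:lines}
\int_J\dist(x,\Sigma_u\cap J)^{-\delta}\,d\Hs^1(x)<\infty .
\end{equation}
\end{thm}

\begin{rmq}
If $\mu\le2$, the theorem applies with every exponent larger than $2$ and gives $\dim_{\Hs}\Sigma_u\le N-2$. At $\mu=3$ the dimension is $N-1$, in agreement with the threshold for Sobolev regularity found in \cite{Bi02,BS,Gm26}.
\end{rmq}

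\begin{proof}
By Proposition \ref{prop:transl} and Poincar\'e's inequality, \eqref{eq:poinc} holds with $\kappa=2$ and $G=|\nabla Y|^2$. Lemma \ref{lem:dim} gives the first claim.

For the second, we use the precise representative of $Y$. By Proposition \ref{prop:fine}$(ii)$, \eqref{eq:neg} and Fubini's theorem, almost every line $\ell$ has the following properties. Every point of $\ell\cap\Omega$ is a Lebesgue point of $Y$. The restriction of $Y$ to $\ell\cap\Omega$ is locally absolutely continuous, and $|Y'|^2+|Y|^{-2/(\mu-2)}$ is locally integrable there. By Proposition \ref{prop:crit}, $Y=0$ on $\Sigma_u\cap\ell$, so this set has zero length.

Let $\rho=\dist(\cdot,\Sigma_u\cap J)$. Hardy's inequality, applied on the components of $J\setminus\Sigma_u$, gives
\[
\int_{J\setminus\Sigma_u}\frac{|Y|^2}{\rho^2}\le4\int_J|Y'|^2<\infty .
\]
Distinguishing whether or not $|Y|^2\ge\rho^{2-\delta}$, and using $2-\delta=(\mu-2)\delta$, we find
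\[
\rho^{-\delta}\le\frac{|Y|^2}{\rho^2}+|Y|^{-\frac2{\mu-2}}\qquad\text{on }J\setminus\Sigma_u .
\]
This proves \eqref{eq:lines}.
\end{proof}

Bounded scalar minimizers have no singular points when $\mu<3$ \cite{Bi02}. In the plane the theorem yields the limit case as well, with no structure condition on $F$. Compare the comments on this case in \cite[Section 5]{BF}.

\begin{cor}\label{cor:plane}
If $N=2$, $m=1$ and (H1), (H2) hold with $\mu=3$, then $\Sigma_u=\emptyset$ for every local minimizer.
\end{cor}

\begin{proof}
The set $\Sigma_u$ carries $D^su$ and is $\Hs^1$-negligible. So $u\in W^{1,1}_{loc}$, and $\diverg DF(\nabla u)=0$. Any $x_0\in\Omega$ is the center of a disk $D\Subset\Omega$ whose boundary misses $\Sigma_u$. By Theorem \ref{thm:AG}, $u$ is $C^1$ with $|\nabla u|\le L$ near $\partial D$, for some $L$. For small $|h|$ the function $z=(u(\cdot+h)-u-L|h|)^+$ thus vanishes near $\partial D$. Since $DF$ is bounded, we may test the equations of $u(\cdot+h)$ and $u$ with $z\chi_D$. Strict monotonicity gives $\nabla z=0$, hence $z=0$, in $D$. So $u$ is Lipschitz in $D$. The equation is then uniformly elliptic, and $u\in C^{1,\alpha}_{loc}(D)$ by De Giorgi's theorem \cite{Gi}.
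\end{proof}

\subsection{Level sets that accumulate on a hyperplane}

For the rest of this section $m=1$, $\mu>3$, $B$ is the open unit ball, and
\[
\gamma=1-\delta=\frac{\mu-3}{\mu-1}\in(0,1).
\]
We now need $F$ to be as degenerate as (H2) allows. We assume that at infinity it is close to an elliptic Finsler integrand:
\begin{itemize}
\item[\textbf{(H4)}] There is a positively $1$-homogeneous $\Phi\in C^2(\R^N\setminus\{0\})$, with $D^2\Phi(p)$ positive definite on $p^\perp$ for $p\ne0$, such that $|D^2F(p)-D^2\Phi(p)|\le\Lambda|p|^{-\mu}$ for $|p|\ge1$.
\end{itemize}
This holds for every radial integrand $f(|p|)$ with $f''(s)$ comparable to $\jp s^{-\mu}$, and in particular for $F_\mu$. Indeed, take $\Phi(p)=f_\infty|p|$ with $f_\infty=\lim_{s\to\infty}f'(s)$. The eigenvalues of $D^2F-D^2\Phi$ at $|p|=s$ are $f''(s)$ and $(f'(s)-f_\infty)/s$, and both are $O(s^{-\mu})$.

Given $a\in(-1,1)$, we foliate $B_a^+=B\cap\{x_N>a\}$ by the graphs of
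\[
v_t(x')=a+t\,(2-|x'|^2),\qquad0<t<2,
\]
and we assign the value $At^\gamma$ to the graph of $v_t$. This defines
\[
b_a=A\tau^\gamma,\qquad\tau(x)=\frac{x_N-a}{2-|x'|^2}.
\]

\begin{lem}\label{lem:barrier}
There is $A>0$, depending only on $F$ and $N$, such that $\diverg DF(\nabla b_a)\ge0$ in $B_a^+$ for every $a\in(-1,1)$.
\end{lem}

\begin{proof}
We split $\diverg DF(\nabla b_a)$ into
\[
D^2\Phi(\nabla b_a):D^2b_a\quad\text{and}\quad(D^2F-D^2\Phi)(\nabla b_a):D^2b_a .
\]
The matrix $D^2\Phi$ is $(-1)$-homogeneous and $D^2\Phi(p)p=0$. Hence the first term is unchanged, at a point where $\tau=t$, if we replace $b_a$ by $\tau$, and then by $(2-|x'|^2)(\tau-t)=x_N-v_t(x')$. It is the anisotropic mean curvature of the level set, written for a graph as in \cite{J}:
\begin{equation}\label{eq:curv}
D^2\Phi(\nabla b_a):D^2b_a=-D^2_{p'}\Phi(-\nabla v_t,1):D^2v_t=2t\sum_{i<N}\partial_{p_ip_i}\Phi(2tx',1)\ge c\,t .
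\end{equation}
The inequality holds because $(2tx',1)$ stays in a compact set of vectors that are not parallel to $e_i$, $i<N$.

On $B_a^+$ we have $0<\tau<2$, $\frac12\le|\nabla\tau|\le C$ and $|D^2\tau|\le C$. So $|\nabla b_a|\ge\frac12A\gamma t^{-\delta}$, which is at least $1$ for large $A$, and $|D^2b_a|\le CAt^{-\delta-1}$. By (H4) the second term is bounded in absolute value by
\[
CA^{1-\mu}\,t^{(\mu-1)\delta-1}=CA^{1-\mu}\,t .
\]
For large $A$ this is smaller than the curvature \eqref{eq:curv}.
\end{proof}

We shall use the following weak maximum principle. Let $H$ be bounded and open, and let $v_1,v_2\in C(\overline H)$ be locally Lipschitz in $H$ with $\diverg DF(\nabla v_1)\ge0=\diverg DF(\nabla v_2)$. Then
\begin{equation}\label{eq:wmp}
\max_{\overline H}(v_1-v_2)=\max_{\partial H}(v_1-v_2).
\end{equation}
Otherwise one tests with $(v_1-v_2-M)^+$, for $M$ strictly between the two maxima, and contradicts the strict monotonicity of $DF$.

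Because the level sets of $b_a$ accumulate on $\{x_N=a\}$, no information on this hyperplane is needed in order to compare a solution with $b_a$.

\begin{lem}\label{lem:comp}
Let $v$ be Lipschitz on $\overline B$ with $\diverg DF(\nabla v)=0$ in $B$, and let $k\in\R$. If $v\ge k+A(x_N-a)^\gamma$ on $\partial B\cap\{x_N\ge a\}$, then
\[
v\ge k+A\Big(\frac{x_N-a}2\Big)^\gamma\qquad\text{in }\overline{B_a^+}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:wmp} the function $z=k+b_a-v$ attains its maximum over $\overline{B_a^+}$ at a boundary point $x$. If $x\in B\cap\{x_N=a\}$, then for small $s>0$
\[
z(x+se_N)-z(x)\ge A(s/2)^\gamma-\operatorname{Lip}(v)\,s>0,
\]
which is impossible. So $x\in\partial B$, where $z\le0$ because $\tau\le x_N-a$. Thus $v\ge k+b_a$, and we conclude since $\tau\ge(x_N-a)/2$.
\end{proof}

\subsection{Minimizers with a Cantor part}

For a nonempty compact set $K\subset(-1,1)$ we write $S_K=\{x\in B:x_N\in K\}$. We consider the condition
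\begin{equation}\label{eq:K}
\int_{-1}^1\dist(y,K)^{-\delta}\,dy<\infty ,
\end{equation}
where the integrand is $+\infty$ on $K$. It says that $K$ is negligible and that its complementary intervals $I_j$ satisfy $\sum|I_j|^{1-\delta}<\infty$. Sums of this kind were studied by Besicovitch and Taylor \cite{BT}.

\begin{thm}\label{thm:lower}
Let $F$ satisfy (H1), (H2) and (H4) with $\mu>3$.
\begin{itemize}
\item[$(i)$] The set $S_K$ is contained in the singular set of some local minimizer in $B$ if and only if \eqref{eq:K} holds.
\item[$(ii)$] Assume \eqref{eq:K}, and let $\theta\ge0$ be a finite measure on $K$ without atoms. There is a local minimizer $u\in BV(B)\cap C(\overline B)$ such that $S_K\subset\Sigma_u$ and
\[
D^cu\res S_K=e_N\,(\Leb^{N-1}\otimes\theta)\res B .
\]
\item[$(iii)$] There is a local minimizer $u\in BV(B)\cap C(\overline B)$ which is not in $SBV_{loc}(B)$ and satisfies
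\[
\dim_{\Hs}\Sigma_u=N-\frac2{\mu-1}.
\]
\end{itemize}
\end{thm}

\begin{rmq}
For the integrand $F_\mu$ on $\R^{m\times N}$, the map $(u,0,\dots,0)$ is again a local minimizer, since deleting the last $m-1$ components of a competitor does not increase its energy. The exponent in Theorem \ref{thm:upper} is therefore optimal for all $N\ge2$, $m\ge1$ and $\mu>3$.
\end{rmq}

\begin{proof}
Steps 1 to 3 prove $(ii)$.

\medskip\noindent\textit{Step 1. Construction of $u$.} With $A$ given by Lemma \ref{lem:barrier}, let
\[
\varphi(y)=\theta([-1,y])+A\gamma\int_{-1}^y\dist(s,K)^{-\delta}\,ds .
\]
This function is continuous and increasing on $[-1,1]$. For $a\in K$ we have $\dist(s,K)\le|s-a|$, hence
\begin{equation}\label{eq:phi}
\sgn(y-a)\,\big(\varphi(y)-\varphi(a)\big)\ge A|y-a|^\gamma\qquad\text{for }a\in K,\ y\in[-1,1].
\end{equation}
We solve the Dirichlet problem with datum $\varphi(x_N)$ by uniform approximation, as Miranda \cite{Mir} did for the area. Let $\varphi_j$ be smooth and nondecreasing, with $\e_j=\|\varphi_j-\varphi\|_\infty\to0$. Smooth data on a ball satisfy the bounded slope condition. So $\int_BF(\nabla v)$ has a minimizer $u_j$ among the Lipschitz functions equal to $\varphi_j(x_N)$ on $\partial B$ \cite[Chapter 1]{Gi}, and $\diverg DF(\nabla u_j)=0$. By \eqref{eq:wmp} the sequence $(u_j)$ converges uniformly to some $u\in C(\overline B)$. Comparison with $\varphi_j(x_N)$ shows that the energies are bounded, so $u\in BV(B)$ and $u_j\to u$ weakly-$*$.

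Let $0\le\zeta\in C^1_c(B)$. For smooth $v$, the convexity of $F$ and the equation give
\[
\int\zeta F(\nabla v)-\int\zeta F(\nabla u_j)\ge\int\zeta\,DF(\nabla u_j)\cdot\nabla(v-u_j)=-\int(v-u_j)\,DF(\nabla u_j)\cdot\nabla\zeta .
\]
We apply this to the mollifications of a function $v\in BV_{loc}(B)$, and then let $j\to\infty$. By Jensen's inequality and lower semicontinuity,
\[
\int\zeta F(Du)\le\int\zeta F(Dv)+C\int|v-u|\,|\nabla\zeta| .
\]
If $v-u$ has compact support, we take $\zeta=1$ near this support. It follows that $u$ is a local minimizer.

\medskip\noindent\textit{Step 2. The level sets over $K$ are flat.} Let $a\in K$. By \eqref{eq:phi}, Lemma \ref{lem:comp} applies to $u_j$ with $k=\varphi(a)-\e_j$. The function $-u_j(-x)$ solves the same equation. The lemma applies to it too, with $-a$ in place of $a$ and $k=-\varphi(a)-\e_j$. In the limit we obtain
\begin{equation}\label{eq:steep}
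\sgn(x_N-a)\,\big(u(x)-\varphi(a)\big)\ge A\Big(\frac{|x_N-a|}2\Big)^\gamma\qquad\text{for }x\in B .
\end{equation}
Since $u$ is continuous, $u=\varphi(a)$ on $B\cap\{x_N=a\}$. As $\gamma<1$, \eqref{eq:steep} also shows that $u$ is not differentiable at any point of this hyperplane. By Theorem \ref{thm:AG}, $S_K\subset\Sigma_u$.

\medskip\noindent\textit{Step 3. The derivative on $S_K$.} For almost every $x'$, the function $\psi=u(x',\cdot)-\varphi$ is continuous and of bounded variation on its interval of definition, and it vanishes on $K$. Let $a\le a'$ be points of $K$ in this interval, and let $(a_i,a_i')$ be the components of $[a,a']\setminus K$. Then
\[
D\psi([a,a']\cap K)=\psi(a')-\psi(a)-\sum_i\big(\psi(a_i')-\psi(a_i)\big)=0 .
\]
Hence $D\psi\res K=0$. Since $D\varphi\res K=\theta$, integration in $x'$ gives $D_Nu\res S_K=(\Leb^{N-1}\otimes\theta)\res B$. For $i<N$, almost every line parallel to $e_i$ misses $S_K$, so $D_iu\res S_K=0$. Finally $S_K$ is Lebesgue negligible and $u$ has no jumps, so $Du\res S_K=D^cu\res S_K$.

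\medskip\noindent\textit{Step 4. Proof of $(i)$.} Condition \eqref{eq:K} is sufficient by $(ii)$. Conversely, assume that $S_K\subset\Sigma_u$, and choose $y_0<1$ with $K\subset(-y_0,y_0)$. By Theorem \ref{thm:upper}, there is a segment $J=\{x'\}\times[-y_0,y_0]\subset B$ for which \eqref{eq:lines} holds. On $J$ we have $\dist(x_N,K)\ge\dist(x,\Sigma_u\cap J)$, and \eqref{eq:K} follows.

\medskip\noindent\textit{Step 5. Proof of $(iii)$.} Define $l_j$ by $l_j^\gamma=2^{-j}(j+1)^{-2}$. Then $l_0=1$ and $l_{j+1}<l_j/2$. Starting from $[-\frac12,\frac12]$, we replace each interval of length $l_j$ by the two intervals of length $l_{j+1}$ at its ends. The resulting Cantor set $K$ is negligible because $2^jl_j\to0$. Stage $j$ creates $2^j$ gaps, each shorter than $l_j$, and
\[
\sum_j2^jl_j^\gamma=\sum_j(j+1)^{-2}<\infty .
\]
So \eqref{eq:K} holds. Let $\theta$ give mass $2^{-j}$ to each interval of stage $j$. An interval $I$ with $l_{j+1}\le|I|<l_j$ meets at most two of them. Hence, for every $0<s<\gamma$,
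\[
\theta(I)\le2^{1-j}=4(j+2)^2\,l_{j+1}^\gamma\le C_s|I|^s .
\]
The measure $\Leb^{N-1}\otimes\theta$ charges $S_K$ and gives mass at most $C_sr^{N-1+s}$ to balls of radius $r$. Therefore $\dim_{\Hs}S_K\ge N-1+\gamma=N-\delta$. The minimizer given by $(ii)$ has $D^cu\ne0$ and $\dim_{\Hs}\Sigma_u\ge N-\delta$. Equality follows from Theorem \ref{thm:upper}.
\end{proof}

\section{Refinement for weighted energies}

We return to the energy $\int w(x)F(Du)$ and now put
\[
\delta=\frac\beta{\mu-1}.
\]
The upper bound goes through fractional differentiability, as in the work of Mingione \cite{Min} on systems with H\"older coefficients. For the examples we adapt the one-dimensional construction of Giaquinta, Modica and Sou\v cek \cite{GMS} to a weight that is minimal on a Cantor set.

\begin{thm}\label{thm:weight}
Let $\mu\ge2$ and $0<\beta\le2$.
\begin{itemize}
\item[$(i)$] Under (H1)--(H3), every local minimizer $u\in BV_{loc}(\Omega,\R^m)$ satisfies $\dim_{\Hs}\Sigma_u\le N-\delta$. If $\beta=2$ and $\mu>2$, then $\Hs^{N-\delta}(\Sigma_u)=0$.
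\item[$(ii)$] If $\delta<1$ and $F=F_\mu$, there are a weight satisfying (H3) and a continuous scalar local minimizer $u$ in $B$ such that $D^cu\ne0$ and $\dim_{\Hs}\Sigma_u=N-\delta$.
\end{itemize}
\end{thm}

\begin{proof}
$(i)$ We may assume $\mu>2$, since the case $\mu=2$ follows by letting $\mu$ decrease to $2$. If $\beta=2$ we argue as in Theorem \ref{thm:upper}. In general, let $0<\kappa<\beta$ and $U\Subset\Omega$. By Proposition \ref{prop:transl} the function
\[
G(x)=\int_{|h|<h_0}\frac{|Y(x+h)-Y(x)|^2}{|h|^{N+\kappa}}\,dh
\]
is integrable on $U$. For a ball $B_r(x)\subset U$ with $2r<h_0$,
\[
\fint_{B_r(x)}|Y-Y_{x,r}|^2\le\fint_{B_r(x)}\fint_{B_r(x)}|Y(y)-Y(z)|^2\,dz\,dy\le Cr^\kappa\fint_{B_r(x)}G .
\]
We apply Lemma \ref{lem:dim} and let $\kappa$ tend to $\beta$.

$(ii)$ Let $K$ and $\theta$ be as in Step 5 above, with $\gamma=1-\delta$. Set $\rho=0$ on $K$ and $\rho(y)=(y-a)(a'-y)/(a'-a)$ on each component $(a,a')$ of $(-2,2)\setminus K$. Then $\rho$ is $1$-Lipschitz, and it is comparable to $\dist(\cdot,K)$ on $[-1,1]$. We take
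\[
w(x)=1+\rho(x_N)^\beta .
\]
For $\beta\le1$, (H3) is clear. For $\beta>1$, the derivative of $\rho^\beta$ vanishes on $K$. By scaling, it has the same $C^{0,\beta-1}$ seminorm on the closure of every component. So (H3) holds in this case too.

With $f$ as in \eqref{eq:model}, define $s(y)>0$ for $y\in[-1,1]\setminus K$ by $(1+\rho(y)^\beta)f'(s(y))=f_\infty$. Since $f_\infty-f'(s)$ is comparable to $\jp s^{1-\mu}$, the function $\jp{s(y)}$ is comparable to $\rho(y)^{-\delta}$. It is therefore integrable by \eqref{eq:K}. Let
\[
u(x)=\theta([-1,x_N])+\int_{-1}^{x_N}s(y)\,dy .
\]
For $x\notin S_K$ the convex function $p\mapsto w(x)F(p)-f_\infty p_N$ is minimal at $p=\nabla u(x)$. Moreover $w(x)F^\infty(p)-f_\infty p_N\ge0$, with equality when $x\in S_K$ and $p=e_N$. Consequently
\[
wF(Dv)-f_\infty D_Nv\ge wF(Du)-f_\infty D_Nu
\]
as measures, for every $v\in BV_{loc}(B)$. If $v-u$ has compact support, then $D_N(v-u)$ has total mass zero. So $u$ is a local minimizer. It is continuous and its Cantor part is $e_N\,(\Leb^{N-1}\otimes\theta)\res B$. It is smooth off $S_K$, and $|\nabla u|\to\infty$ at every point of $S_K$. Hence $\Sigma_u=S_K$, which has dimension $N-\delta$ by Step 5 and $(i)$.
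\end{proof}

\section{An open question}

Our examples are unions of hyperplanes. They prove optimality when the codimension $\delta$ is less than $1$, which in the autonomous case means $\mu>3$. We do not know the largest possible dimension of $\Sigma_u$ for vector-valued minimizers when $2<\mu\le3$. For scalar minimizers the value $\mu=3$ remains in dimension $N\ge3$. Can $\Sigma_u$ be nonempty in this case, under (H1) and (H2) alone? The proof of Corollary \ref{cor:plane} does not decide this, because an $\Hs^{N-1}$-negligible set may then meet every small sphere around one of its points.

\section{Conclusion and perspective}

For every $\mu>3$, the largest Hausdorff dimension of the singular set of a minimizer of a $\mu$-elliptic energy of linear growth is exactly $N-\frac2{\mu-1}$. In the same range minimizers can be continuous and have a Cantor part. Since this dimension tends to $N$ as $\mu\to\infty$, no bound below $N$ can be added to the theorem of Anzellotti and Giaquinta for all integrands at once.

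In our examples the singular hyperplanes are level sets of $u$ with zero anisotropic mean curvature. It would be interesting to know whether, under (H4), the singular set of a scalar minimizer is always a union of $\Phi$-minimal hypersurfaces. A second problem is to treat energies of the symmetric gradient, for which the inner variations of Section 3 have to be modified.

\end{document}
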